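# Historic behaviour is locally generic for smooth skew products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a hyperbolic automorphism of the 2-torus, a closed connected manifold of dimension at least two, and $1\le r<\infty$. In the space of all $C^r$ skew-product diffeomorphisms with this base and fibre, we find an open set in which a Baire generic map has divergent Birkhoff averages at Lebesgue almost every point. These maps have no physical measure and no natural measure, and their emergence is at least stretched exponential. This solves the Baire generic form of Takens' last problem for skew products.

## 1. Introduction

A point $z$ has *historic behaviour* for a map $F$ if its empirical measures
$$e_n^F(z)=\frac1n\sum_{j=0}^{n-1}\delta_{F^j z}$$
do not converge. Following Ruelle [R], Takens [T2] asked whether there are persistent classes of smooth systems for which such points have positive Lebesgue measure. The best previous answers are of three kinds.

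* **Dense sets.** Building on Colli–Vargas [CV], Kiriki and Soma [KS] found historic wandering domains for a dense set of maps in every Newhouse domain of $C^r$ surface diffeomorphisms, $2\le r<\infty$. Berger and Biebler [BB] treated $r=\infty,\omega$. See also [Ba, KLNSV, KNS]. These sets are not known to be residual.
* **Residual subsets of special closed sets.** Extending Hofbauer–Keller [HK], Talebi proved genericity inside the maximal bifurcation locus of rational maps [Ta1] and inside the Anosov–Katok class [Ta2].
* **Classes that preserve a degeneracy.** Examples are the saddle connections of Bowen's eye [T1] and neutral fixed points [CL]. The skew products of [BM, CYZ], and the further examples obtained by Barrientos and Chavez [BC] from the arcsine law, are of this kind. They need invariant boundary sections and a drift that is exactly zero.

Talebi [Ta2] asks whether there is an *open* set of dynamics in which historic behaviour on a set of positive measure is *generic*. For skew products, the known generic results point the other way. Generic partially hyperbolic skew products with circle fibres have finitely many physical measures, whose basins cover almost every point (Viana–Yang [VY]). Even the non-generic ones have low emergence (Costa–Poletti [CP]).

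### Results

Let $A$ be a hyperbolic automorphism of $\mathbb T^2$. Let $\mathrm{Skew}^r_A(M)$ be the space of all $C^r$ diffeomorphisms of $\mathbb T^2\times M$ of the form
$$F(\omega,p)=(A\omega,f_\omega(p)),$$
with the $C^r$ topology. No constraint is placed on the fibre maps. Let $\Sigma=\{0,1\}^{\mathbb Z}$.

**Theorem A.** *Let $M$ be a closed connected manifold of dimension $d\ge2$, and let $1\le r<\infty$. There are a nonempty $C^1$-open set $\mathcal U\subset\mathrm{Skew}^r_A(M)$ and a $C^r$-residual set $\mathcal R\subset\mathcal U$ with the following properties.*

1. *For each $F\in\mathcal U$ there is a continuous affine injection $\nu\mapsto\mu^F_\nu$ from the shift-invariant probabilities on $\Sigma$ to the $F$-invariant probabilities.*
2. *For each $F\in\mathcal R$ and each $\nu$ there are times $n_j\to\infty$ such that*
$$e^F_{n_j}(z)\to\mu_\nu^F\qquad\text{for Lebesgue almost every }z\in\mathbb T^2\times M .$$

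*The same holds with a compact interval as fibre, in the space of $C^r$ skew products whose fibre maps need not be invertible.*

Write $\mathsf d$ for the Wasserstein distance. Berger's *emergence* $\mathcal E_F(\delta)$ is the least cardinality of a set $\mathcal P$ of probabilities with $\limsup_n\int \mathsf d(e^F_n(z),\mathcal P)\,dz<\delta$; see [Be2].

**Corollary B.** *Let $F\in\mathcal R$.*

1. *Lebesgue almost every point has historic behaviour. In particular $F$ has no physical measure.*
2. *For every absolutely continuous probability $\mathfrak m$, the averages $\frac1n\sum_{j<n}F^j_*\mathfrak m$ diverge. That is, $F$ has no natural measure.*
3. *There is $\kappa>0$ with $\mathcal E_F(\delta)\ge\exp(\delta^{-\kappa})$ for all small $\delta$.*

Thus Talebi's question has a positive answer for skew products. The divergence is not inherited from the base, which is ergodic for Lebesgue measure.

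Question 1 of [BC] asks whether skew products with one-dimensional fibres and historic behaviour almost everywhere have natural measures. The interval case shows that in general they do not. We do not check the ergodicity hypothesis used in that paper.

Genericity here is among skew products over $A$, and $\mathcal U$ depends on $r$. The theorem does not settle the problem in the full diffeomorphism group, nor for $r=\infty$.

### Method

A Baire argument requires arbitrarily small perturbations that steer a definite amount of volume. We steer almost all of it, starting from any map in the open set.

1. We create a fibrewise homoclinic tangency that persists over an open disc of the base (§4). Raising the order of a tangency by combining two tangencies is an idea of Gonchenko, Turaev and Shilnikov [GTS]. The outcome resembles Berger's paratangencies [Be1], with the moving base point as parameter.
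2. We build a trap (§5). As in [CV], each passage through the tangency squares the error. Here the perturbation reads the future of the base orbit, so that each return happens when the tangency is available.
3. We add a rare, tiny, random kick that sends nearly every orbit into the trap, whatever its earlier behaviour (§6).

## 2. The open set

Fix $A$, $r$ and $d\ge1$, and put $m=r+2$.

**The base.** The eigenvalues of $A$ have moduli $\lambda^{\pm1}$, with $\lambda>3/2$. Choose a flat metric with isometric local coordinates $(a,b)$ in which $A(a,b)=(\pm\lambda a,\pm b/\lambda)$. Scale it so that the square $|a|,|b|\le2$ around the fixed point $0$ is embedded. Let $W$ be a closed square disjoint from that one, and put
$$N=\{|a|,|b|\le1\},\qquad E=\{1.2\le a\le1.4,\ |b|\le1\}.$$

**The fibre.** Put $\sigma=(4\lambda)^{20r}$. Let $I_0,I_1$ be the closed intervals of radius $2/\sigma$ centred at $-\frac12,\frac12$. Let $J=[-\frac14,\frac14]$ and $S=[2,4]$. Choose a smooth $h_0:[-4,4]\to[-3,3]$ such that

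* $h_0=-\sigma(x+\frac12)$ on $I_0$ and $h_0=\sigma(x-\frac12)$ on $I_1$;
* $|h_0|\ge2$ outside $I_0\cup I_1$;
* $h_0=3$ for $|x|\ge\frac34$.

Then choose a smooth $h:\mathbb T^2\times[-4,4]\to[-3,3]$ such that

* $h(\omega,x)=h_0(x)$ if $x\in I_0\cup I_1$ or $\omega\in N$;
* $h=x^2+v(\omega)$ on $W\times J$, where $v$ is affine and equals $-1$ and $1$ on two opposite sides of $W$;
* $h=10(a-1.3)$ on $E\times S$.

So there is a horseshoe over every base point and a fold over $W$. Over $N$ there is a sink, whose image sweeps across the horseshoe over $E$.

Let $B=[-1,1]^{d-1}$ and $D=[-4,4]\times B$. Let $\mathcal U_D$ be the Baire space of all $C^r$ maps
$$F(\omega,x,y)=(A\omega,X(\omega,x,y),Y(\omega,x,y))$$
of $\mathbb T^2\times D$ into itself, invertible or not, such that
$$\|X-h\|_{C^1}<\varepsilon,\qquad \|Y\|_{C^1}<\varepsilon. \tag{$*$}$$
Here $\varepsilon>0$ is sufficiently small in terms of $A,r,d,h$ only. In particular $2\varepsilon\le(2\sigma)^{-12}$. If $d=1$, the variable $y$ is absent.

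We shall prove the following, which includes the interval case of Theorem A.

**Theorem 2.1.** *The conclusions of Theorem A hold for $\mathcal U_D$, with phase space $\mathbb T^2\times D$.*

*Deduction of Theorem A.* Take a Morse function on $M$ with exactly one local minimum. We may assume that it equals $|p|^2/2$ in a Euclidean ball chart containing $D$. A time map $f_*$ of its downward gradient flow is then a homothety $p\mapsto tp$ on $D$, with $t>0$ as small as we wish. The maps
$$f_\omega(x,y)=(h(\omega,x)+ty_1,\,-tx,\,ty_2,\dots,ty_{d-1})$$
embed $D$ in its interior and satisfy $(*)$.

They are isotopic to $f_*|_D$ through embeddings into $\operatorname{int}D$, smoothly in $\omega$: shrink $h$ to zero, then rotate the $(x,y_1)$-plane. Isotopy extension gives a smooth family of diffeomorphisms $k_\omega$, supported in a fixed compact subset of $\operatorname{int}D$, with $k_\omega f_*=f_\omega$ on $D$. Let $\mathcal U$ be a small $C^1$ neighbourhood of $(\omega,p)\mapsto(A\omega,k_\omega f_*(p))$.

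Restriction $\mathcal U\to\mathcal U_D$ is continuous. It is also open, because a $C^r$-small change on $\mathbb T^2\times D$ extends to a $C^r$-small change on $\mathbb T^2\times M$. Hence residual sets pull back to residual sets.

It remains to see that, for $F\in\mathcal U$, almost every orbit enters $\mathbb T^2\times D$. Near an orbit that never does, the fibre maps are $C^1$-close to $f_*$. The Morse function is a strict Lyapunov function for $f_*$, so the fibre coordinate eventually stays in a small neighbourhood of one critical point. That point is not the minimum, so it has an expanding direction. By the usual cone argument, the points staying forever in this neighbourhood lie, in each fibre, on a Lipschitz graph of positive codimension. They and their preimages form a null set. ∎

From now on we work in $\mathcal U_D$. Constants $C$ may depend on the map being perturbed, but not on the integers that tend to infinity.

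## 3. Leaves and flights

Call $\mathbb T^2\times I_i\times B$, $i=0,1$, the *strips*. An orbit that stays in the strips has an itinerary of zeros and ones.

A *vertical graph* is a continuous $g:\mathbb T^2\times B\to[-1,1]$ that is 1-Lipschitz in $y$. Put
$$\Delta_g(\omega,x,y)=x-g(\omega,y).$$
On $I_i$, the function $x\mapsto\Delta_g(F(\omega,x,y))$ changes sign, and its difference quotients have modulus within $2\varepsilon$ of $\sigma$. Its zero $g'(\omega,y)$ is a vertical graph, the *pull-back* of $g$ by the symbol $i$. The $1/(2\sigma)$-neighbourhood of $g'(\omega,y)$ lies in $I_i$. On the $i$th strip,
$$\tfrac\sigma2|\Delta_{g'}|\le|\Delta_g\circ F|\le2\sigma|\Delta_{g'}|. \tag{1}$$

A *horizontal graph* is a continuous $u:\mathbb T^2\times[-1,1]\to B$ that is 1-Lipschitz in $x$. The image of the part of $\{y=u\}$ in the $i$th strip is a graph $\{y=u'\}$, the *push-forward* of $u$. It is defined and 1-Lipschitz in $x$ even for $|x|\le 3/2$. If $x\in I_i$ and $F(\omega,x,y)=(\omega',x',y')$ with $|x'|\le1$, comparison with $F(\omega,x,u(\omega,x))$ gives
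$$|y'-u'(\omega',x')|\le2\varepsilon|y-u(\omega,x)|. \tag{2}$$

So these operations contract the sup distance by $2/\sigma$ and $2\varepsilon$. Let $\alpha\in\Sigma$. Pull-backs along $\alpha_0\dots\alpha_{n-1}$ converge to a *stable leaf* $w_\alpha$. Push-forwards along $\alpha_{-n}\dots\alpha_{-1}$ converge to an *unstable leaf* $u_\alpha$. In each fibre both leaves are $\frac12$-Lipschitz, so they meet in a single point $H_F(\omega,\alpha)$.

This point depends continuously on $(F,\omega,\alpha)$, and $H_F$ semiconjugates $A\times\text{shift}$ to $F$. By (1) and (2), it is the only point over $\omega$ that has a full orbit with itinerary $\alpha$. Define
$$\mu^F_\nu=(H_F)_*(\mathrm{Leb}\times\nu).$$
Forward itineraries recover $\nu$ from $\mu^F_\nu$. This proves the first assertion of Theorem 2.1. For periodic $\alpha$, write $\mu_\alpha^F$ when $\nu$ is the invariant measure on its orbit.

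**Lemma 3.1.** *Suppose $F$ is $C^\infty$ on the strips. Then $u_\alpha$ and $w_\alpha$ are $C^{2m+1}$, and $\|Dw_\alpha\|\le\varepsilon$. If $g$ is a $C^{2m}$ vertical graph and $g_\beta$ is its pull-back along a word $\beta$ beginning with $\alpha_0\dots\alpha_{n-1}$, then*
$$\|g_\beta-w_\alpha\|_{C^m}\le C(2/\sigma)^{n/2},$$
*where $C$ depends only on $F$ and a bound for $\|g\|_{C^{2m}}$.*

*Proof.* Differentiating $X(\omega,g',y)=g(A\omega,Y(\omega,g',y))$ gives
$$\|\partial_yg'\|\le4\varepsilon/\sigma,\qquad\|\partial_\omega g'\|\le(2/\sigma)(\lambda\|\partial_\omega g\|+2\varepsilon).$$
So $\|Dg'\|\le\varepsilon$ after boundedly many pull-backs. From then on, $(\omega,y)\mapsto(A\omega,Y(\omega,g',y))$ has derivative of norm at most $2\lambda$. Differentiating $j\ge2$ times gives
$$\|D^jg'\|\le(2/\sigma)(2\lambda)^j\|D^jg\|+P_j,$$
where $P_j$ is bounded in terms of $F$ and the lower derivatives of $g,g'$. The coefficient is less than $1$ for $j\le2m+2$. By induction on $j$ in this range, all pull-backs of a $C^j$ graph are bounded in $C^j$.

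Push-forward preserves $\|Du\|\le1$, and the map taking $(\omega',x')$ to its preimage $(\omega,x)$ has derivative of norm at most $2\lambda$. The same argument applies, with coefficient $2\varepsilon(2\lambda)^j<1$.

Starting from the zero graphs gives the regularity of the leaves. Finally $\|g_\beta-w_\alpha\|_{C^0}\le2(2/\sigma)^n$, and we apply the interpolation inequality $\|\cdot\|_{C^m}\le C\|\cdot\|_{C^0}^{1/2}\|\cdot\|_{C^{2m}}^{1/2}$. ∎

In §§3–6 we fix a $C^\infty$ map $F\in\mathcal U_D$ and a periodic $\alpha\in\Sigma$. Write $u=u_\alpha$ and $w=w_\alpha$. The perturbations in §§4–5 vanish on the strips, so they do not change the leaves or the pull-backs.

Consider the word of length $n$
$$\beta_n=\alpha_0\dots\alpha_{\lfloor n/2\rfloor-1}\ \alpha_{-\lceil n/2\rceil}\dots\alpha_{-1}.$$
For a $C^{2m}$ function $\xi:\mathbb T^2\to[-\frac12,\frac12]$, let $g_n^\xi$ be its pull-back along $\beta_n$. Lemma 3.1 gives
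$$\|g_n^\xi-w\|_{C^m}\le C(2/\sigma)^{n/4}. \tag{3}$$

**Lemma 3.2 (flights).** *If $|\Delta_{g^\xi_n}(z)|\le\rho\le\frac12(2\sigma)^{-n}$, then $z$ follows the itinerary $\beta_n$, and $F^nz=(\omega',x',y')$ satisfies*
$$|x'-\xi(\omega')|\le(2\sigma)^n\rho,\qquad|y'-u(\omega',x')|\le C(2\varepsilon)^{n/2}.$$

*Proof.* Apply (1) inductively. Before the last step the error is less than $1/(2\sigma)$, so the orbit is in the prescribed strip. Then apply (2) to the last $\lceil n/2\rceil$ steps. ∎

## 4. A tangency over an open set of the base

An *excursion* is an orbit segment $z_j=(\omega_j,x_j,y_j)$, $0\le j\le q$, such that

* $y_0=u(\omega_0,x_0)$;
* each $x_j$ with $j<q$ lies in the interior of $I_0$, $I_1$ or $J$, and $x_0,x_{q-1}\in\operatorname{int}J$;
* the base points $\omega_j$ with $j<q$ and $x_j\in J$, called the *fold sites*, are distinct.

Near $(\omega_0,x_0)$ define
$$\Phi(\omega,x)=\Delta_w\big(F^q(\omega,x,u(\omega,x))\big).$$
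The excursion is a *tangency* if $\Phi=\partial_x\Phi=0\ne\partial_x^2\Phi$ at $(\omega_0,x_0)$. Then $\Phi(\omega,\cdot)$ has a critical point $c(\omega)$ and a critical value $V(\omega)=\Phi(\omega,c(\omega))$. Both are $C^{2m}$ near $\omega_0$.

We use one kind of perturbation repeatedly.

**(P)** Let $\chi(\omega,x)$ be a smooth bump equal to $1$ near $(\omega_{q-1},x_{q-1})$. Take it supported in $\mathbb T^2\times\operatorname{int}J$, away from all other fold sites under consideration. Add $\chi\cdot\psi(A\omega,Y)$ to $X$, where $\psi$ is a small function on $\mathbb T^2\times B$. For orbits near the excursion, this leaves the first $q-1$ steps unchanged and adds $\psi(\omega_q,y_q)$ to $x_q$. In particular, we can add any small function of $\omega$ to $\Phi$ and $V$.

**Proposition 4.1.** *Arbitrarily $C^r$-close to $F$ there is a map $F_1$, equal to $F$ outside $\mathbb T^2\times J\times B$, with a tangency for which $V\equiv0$ on a disc $G$ around $\omega_0$.*

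*Proof.* List the monomials in $(a,b)$ of degrees $1,\dots,r$ in order of nondecreasing degree. Say that a tangency has *level $j$* if the first $j$ monomials have zero coefficient in the Taylor expansion of $V$ at $\omega_0$.

We claim that, for each $j$, an arbitrarily $C^r$-small smooth perturbation supported in $\mathbb T^2\times J\times B$ produces any prescribed number of tangencies of level $j$ with disjoint sets of fold sites.

**Level 0.** Take $q=1$. On $W\times J$, the function $\Phi$ is within $1/100$ of $x^2+v(\omega)-x_*$, where $x_*=\pm\frac12$ is the centre of $I_{\alpha_0}$. Its minimum over $J$ is therefore attained in the interior. The minimum is negative where $v=-1$ and positive where $v=1$. So it vanishes somewhere on each of any number of disjoint segments joining these sides of $W$. Adding a small positive multiple of $\chi\cdot(x-x_0)^2$ to $X$ makes each such minimum nondegenerate.

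**Inductive step.** It suffices to turn two tangencies of level $j-1$ into one of level $j$, with fold sites arbitrarily close to theirs. Denote their initial base points by $\omega^1,\omega^2$ and their other data by $q_i,\Phi_i,c_i,V_i$. Let $Z$ be the $j$th monomial and $k$ its degree. By (P), we may assume that its coefficients $\kappa_1,\kappa_2$ in $V_1,V_2$ are nonzero.

*Step 1: joining the excursions.* Since $A$ is topologically mixing, there are points $\omega_{(n)}\to\omega^1$ with
$$\omega'_{(n)}:=A^{q_1+n}\omega_{(n)}\to\omega^2 .$$
Extend $c_2$ from a neighbourhood of $\omega^2$ to a $C^{2m}$ function $\mathbb T^2\to J$. For $|\eta|\le2^{-n}$, put $\xi=c_2+\eta$ and $g=g^\xi_n$.

By (3), the function $\Delta_g(F^{q_1}(\omega,x,u(\omega,x)))$ tends to $\Phi_1$ in $C^m$, uniformly in $\eta$. Its critical value therefore tends to $V_1$ in $C^r$. Use (P) on the first excursion to add a polynomial in $\omega$ of degree at most $k$, so that the $k$-jet of this critical value at $\omega_{(n)}$ equals the $k$-jet of $V_1$ at $\omega^1$. The polynomial tends to zero.

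Call the corrected function $\Psi(\omega,x)$, and let $x_{(n)}$ be its critical point over $\omega_{(n)}$. Call $(\omega_{(n)},x_{(n)})$ the *centre*. There $\Psi=\partial_x\Psi=0$ and $|\partial_x^2\Psi|\ge C^{-1}$.

The orbit starting on the unstable leaf at the centre lands on the graph of $g$ and follows $\beta_n$. By Lemma 3.2 it then shadows the second excursion. For large $n$ it is therefore an excursion of length $q_1+n+q_2$. Let $\Phi$ be its associated function.

Let $(\omega',x',y')$ be the image of $(\omega,x,u(\omega,x))$ after $q_1+n$ steps, and set
$$\Phi^0(\omega,x)=\Phi_2(\omega',x').$$
Then
$$|\Phi-\Phi^0|\le C|y'-u(\omega',x')|. \tag{4}$$

*Step 2: cancelling a coefficient for $\Phi^0$.* The function $\Delta_\xi\circ F^n$ vanishes on the graph of $g$. Hence $x'-\xi(\omega')=\Psi\Theta$ near the centre, for a $C^m$ function $\Theta$. By (1), its value $\theta$ at the centre satisfies $|\theta|\ge(\sigma/2)^n$. Consequently
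$$\Phi^0=\Phi_2\big(\omega',c_2(\omega')+\eta\big)+\Psi\Gamma, \tag{5}$$
where $\Gamma$ is $C^m$ and its value at the centre is
$$\gamma=\theta\cdot\partial_x\Phi_2\big(\omega'_{(n)},c_2(\omega'_{(n)})+\eta\big).$$
The first term of (5) does not depend on $x$. So if $\gamma\neq0$, the centre is a nondegenerate critical point of $\Phi^0$ in $x$, with second derivative $\gamma\,\partial_x^2\Psi$.

Put $s=\omega-\omega_{(n)}$. The critical value of $\Psi$ is $P(s)+O(|s|^{k+1})$, where $P$ is the homogeneous part of degree $k$ of $V_1$. At the critical point of $\Psi$, we thus have $\partial_x(\Psi\Gamma)=O(|s|^k)$. So the critical points of $\Psi$ and $\Psi\Gamma$ differ by $O(|s|^k)$. Since $2k\ge k+1$, the critical value of $\Phi^0$ is
$$V^0=\Phi_2\big(\omega',c_2(\omega')+\eta\big)+\gamma P(s)+O(|s|^{k+1}). \tag{6}$$
The implied constants here may depend on $n$; we only use (6) as an identity of $k$-jets.

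Pass to the variable $s'=\omega'-\omega'_{(n)}=A^{q_1+n}s$. Since $A$ is diagonal, each monomial is only rescaled. In particular $Z(s)=\tau_nZ(s')$, where $C^{-1}\lambda^{-kn}\le|\tau_n|\le C\lambda^{kn}$.

The number $\gamma$ depends continuously on $\eta$. At $\eta=\pm2^{-n}$ it has opposite signs and modulus at least $C^{-1}(\sigma/4)^n$. Since $\sigma/4>\lambda^r$, for large $n$ we can choose $\eta$ with
$$\gamma\tau_n\kappa_1=-\kappa_2 .$$
Then $|\gamma|\ge C^{-1}\lambda^{-kn}$.

In the variable $s'$, the $k$-jet of the first term of (6) tends to that of $V_2$. Hence the constant term of $V^0$ and the coefficients of its first $j$ monomials in $s'$ all tend to zero.

*Step 3: passing from $\Phi^0$ to $\Phi$.* In this step, $K,K_1,K_2,K_3$ depend only on $A,r,d,h$. They do not depend on $\varepsilon$ or $F$.

By $(*)$, $\|DF\|\le\Lambda$ for a constant $\Lambda\ge2$ of this kind. The chain rule gives $\|D^iF^n\|\le C\Lambda^{in}$ for $i\le2m$. The higher derivatives of $F$ affect only $C$.

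For suitable $K$ and large $n$, Lemma 3.2 applies throughout the ball of radius $K^{-n}$ about the centre, and gives $|x'-\xi(\omega')|\le2^{-n}$ there. On this ball, $\Phi$ and $\Phi^0$ have $C^{2m}$ norm at most $CK^n$. By (4), they differ by at most $C(2\varepsilon)^{n/2}$. Rescaling the ball and interpolating gives
$$\|\Phi-\Phi^0\|_{C^m}\le CK_1^n\varepsilon^{n/4}.$$

At the centre, $|\partial_x^2\Phi^0|\ge C^{-1}\lambda^{-kn}$, and third derivatives are at most $CK^n$. So, if $\varepsilon$ is small enough, $\Phi(\omega_{(n)},\cdot)$ has a nondegenerate critical point within $CK_2^n\varepsilon^{n/4}$ of $x_{(n)}$, with a comparable second derivative.

By implicit differentiation, the Taylor coefficients of order at most $k$ of a critical value are universal polynomials in $1/\partial_x^2\Phi$ and in the derivatives of $\Phi$ of order at most $k+1$, evaluated at the critical point. Thus the $k$-jets of the critical values of $\Phi$ and $\Phi^0$, in the variable $s'$, differ by at most $CK_3^n\varepsilon^{n/4}$. We require $K_3\varepsilon^{1/4}<1$, so that this tends to zero.

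Now use (P) on the second excursion to subtract the constant term and the first $j$ monomials of the critical value of $\Phi$. This subtracts a polynomial in $s'$ whose coefficients tend to zero. The bumps and $q_2$ do not depend on $n$, so the total perturbation tends to zero in $C^r$. We obtain a tangency of level $j$, which proves the claim.

**Flattening.** At the last level, $V$ has zero $r$-jet at $\omega_0$. Since $V$ is $C^{r+1}$, its product with a cutoff at scale $\delta$ around $\omega_0$ has $C^r$ norm $O(\delta)$. Subtract this product using (P). ∎

Fix $F_1$, its tangency and its length $q$. Shrink $G$ so that (P) applies over $G$, and extend $c$ from $G$ to a $C^{2m}$ function $\mathbb T^2\to J$. For $\omega\in G$, with $|x-c(\omega)|$ and $|y-u(\omega,x)|$ small,
$$|\Delta_w(F_1^q(\omega,x,y))|\le C\big(|x-c(\omega)|^2+|y-u(\omega,x)|\big). \tag{7}$$

## 5. The trap

We need one estimate on the base.

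**Lemma 5.1.** *Let $I$ be an unstable segment of length at least $1/5$, and let $O$ be a disc of radius $\rho\le1/2$. For $t,T\ge0$, the proportion of $\omega\in I$ such that $A^j\omega\notin O$ for all $t\le j<t+T$ is at most*
$$C\exp\Big(-\frac{\rho^2T}{C\log(1/\rho)}\Big).$$
*The same bound holds for Lebesgue measure on $\mathbb T^2$.*

*Proof.* By minimality of the unstable foliation, every sufficiently long unstable segment meets every stable segment of length $1$. Applying a power of $A$, we find $C_0$ such that every unstable segment of length at least $C_0/\rho$ meets every stable segment of length $\rho$. It therefore contains a subsegment of length $\rho/2$ in $O$.

Call a segment *standard* if its length lies in $[C_0/\rho,2C_0/\rho]$. Choose $j\le C\log(1/\rho)$ with $\lambda^j\ge16C_0/\rho^2$. Cut a standard segment into pieces whose images under $A^j$ are standard. The pieces have length at most $\rho/8$, so those inside $O$ make up a proportion at least $\rho^2/(8C_0)$. Discard them, apply $A^j$ to the others, and repeat.

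Starting from $A^{t+j}I$ cut into standard segments gives the first bound. Averaging over translates of $I$ gives the second. ∎

For all large $k$, choose pairwise disjoint discs $G_k\subset G$ of radius $k^{-2}$. Let $\chi_k:\mathbb T^2\to[0,1]$ be smooth, supported in $G_k$, and equal to $1$ at distance at least $e^{-k}$ from the complement of $G_k$. We may assume $\|D^i\chi_k\|\le Ce^{ik}$ for $i\le r$. Put
$$L_k=k^6,\qquad\rho_k=(2\sigma)^{-5L_k},$$
and
$$\psi_k(\omega,y)=\sum_{n=L_k}^{2L_k}\chi_k(A^n\omega)\prod_{L_k\le j<n}\big(1-\chi_k(A^j\omega)\big)\,(g_n^c-w)(\omega,y).$$
Adding $\psi_k$ to the $x$-coordinate moves a point off the stable leaf, so that it reaches the fold when the base reaches $G_k$. By (3) and the choice of $\sigma$,
$$\|\psi_k\|_{C^r}\le CL_k\big(L_ke^k\lambda^{2L_k}\big)^r(2/\sigma)^{L_k/4}\le C3^{-L_k}. \tag{8}$$

Let $k_0$ be large, and put
$$\ell=k_0^7,\qquad\vartheta=e^{-k_0/6}.$$
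Call $\omega$ *good* if, for every $k\ge k_0$, the sequence $\chi_k(A^j\omega)$, $L_k\le j\le k^8$, takes only the values $0$ and $1$ and has no $L_k$ consecutive zeros.

**Lemma 5.2.** *For $a\in[1.2,1.4]$ outside a set of length at most $\vartheta^2$, every point $(a,b)\in E$ is good.*

*Proof.* Exclude $a$ if, for some $k\ge k_0$, the orbit of $(a,0)$ up to time $k^8$ either comes within $2e^{-k}$ of $\partial G_k$, or avoids $G_k$ for $L_k$ consecutive times.

A segment of bounded length meets the $2e^{-k}$-neighbourhood of $\partial G_k$ in length at most $Ce^{-k/2}$. With Lemma 5.1, this bounds the excluded length by
$$\sum_{k\ge k_0}Ck^8\big(e^{-k/2}+e^{-k^2/(C\log k)}\big)\le\vartheta^2 .$$
At times $j\ge L_k$, the orbits of $(a,b)$ and $(a,0)$ are within $\lambda^{-L_k}<e^{-k}$ of each other. The lemma follows. ∎

**The entrance.** Over $N$, the fibre maps send $S\times B$ into itself. They are $2\varepsilon$-Lipschitz there in all variables, including $\omega$. For $a\in[1.2,1.4]$, put
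$$z_a=F_1^\ell\big(A^{-\ell}(a,0),\,3,\,0\big),\qquad\varphi(a)=\Delta_w(F_1z_a).$$
The fibre coordinate of $z_a$ lies in $S\times B$ and has $a$-derivative at most $4\varepsilon$. The formula for $h$ on $E\times S$ and the bound $\|Dw\|\le\varepsilon$ give $9\le\varphi'\le11$. They also show that $\varphi$ has a zero $a_0\in[1.24,1.36]$.

Pack $[a_0,a_0+\vartheta]$ with intervals of length $\lambda^{-\ell}$. In one of them, say $I_*$, the exceptional set of Lemma 5.2 has relative length at most $2\vartheta$. Choose $a_*\in I_*$ and set
$$\tau=-\varphi(a_*),\qquad Q=I_*\times[-\lambda^{-2\ell},\lambda^{-2\ell}]\subset E .$$
Then $|\tau|\le11\vartheta$, and $A^{-i}Q\subset N$ for $1\le i\le2\ell$.

**The perturbation.** Define $F_2$ by making two changes to $F_1$.

1. Apply (P) to the tangency, with
$$\psi(\omega,y)=\sum_{k\ge k_0}\chi_k(A^{-q}\omega)\,\psi_{k+1}(\omega,y).$$
2. Add $\tilde\chi(\omega,x)\big(\psi_{k_0}(A\omega,Y)+\tau\big)$ to $X$. Here $\tilde\chi$ is a fixed smooth function that equals $1$ on $E\times S$ and vanishes when $\omega\in N$ or $x\le1$.

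By (8), $F_2\to F_1$ in $C^r$ as $k_0\to\infty$.

**Lemma 5.3.** *Let $k_0$ be large. Consider an $F_2$-orbit whose base point at time $0$ is a good point $\omega\in Q$, and whose fibre coordinate at time $-\ell$ lies in $S\times B$. From time $1$ on, the orbit is a concatenation of cycles indexed by $k\ge k_0$. The $k$th cycle consists of a flight with itinerary $\beta_{n_k}$, where $L_k\le n_k\le2L_k$, followed by $q$ further steps.*

*Proof.* Write $\omega=(a,b)$, and let $z$ be the point at time $0$. Between times $-\ell$ and $0$, the base orbits of $z$ and $z_a$ are within $\lambda^{-\ell}$ of each other. Contraction on $S\times B$ gives $\operatorname{dist}(z,z_a)\le C\lambda^{-\ell}$. Since $\ell=k_0L_{k_0}$,
$$|\Delta_w(F_1z)+\tau|\le C\lambda^{-\ell}\le\rho_{k_0}.$$
By the second change, the inequality
$$|\Delta_w-\psi_k|\le\rho_k \tag{9}$$
holds for $k=k_0$ at time $t_{k_0}=1$.

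Suppose that the earlier cycles are complete at time $t_k$, and that (9) holds then. We have $t_k\le1+\sum_{j<k}(2L_j+q)$, so $t_k+2L_k\le k^8$. Since $\omega$ is good, exactly one weight in the sum defining $\psi_k(A^{t_k}\omega,\cdot)$ is nonzero, and it equals $1$. Let $n=n_k$ be its index. Then $\chi_k(A^{t_k+n}\omega)=1$, and (9) says that $|\Delta_{g_n^c}|\le\rho_k$.

By Lemma 3.2, the orbit follows $\beta_n$ and arrives over $G_k$ with
$$|x-c|\le(2\sigma)^{-3L_k},\qquad|y-u|\le C(2\varepsilon)^{L_k/2}\le C(2\sigma)^{-6L_k}.$$
By (7), $q$ further steps of $F_1$ would give
$$|\Delta_w|\le C(2\sigma)^{-6L_k}\le\rho_{k+1},$$
where the last inequality uses $L_{k+1}/L_k\to1$. The discs are disjoint, so the first change adds exactly $\psi_{k+1}$ at the last of these steps. Thus (9) holds for $k+1$ at time $t_{k+1}=t_k+n+q$. ∎

## 6. Sending almost all orbits into the trap

We have no information about typical orbits of $F_2$. They might avoid the entrance by staying near the horseshoe whenever the base approaches $Q$. A random perturbation rules this out.

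**Lemma 6.1.** *Suppose that $\omega,\dots,A^{j-1}\omega\in N$, and let $y\in B$. The set of $x$ for which the fibre coordinate of $F_2^j(\omega,x,y)$ is outside $S\times B$ has length at most $8(4/\sigma)^{j-1}$.*

*Proof.* While the base stays in $N$, a point outside the strips enters $S\times B$ within two steps and remains there. So an exceptional point follows some word of length $j-1$. By (1), its $x$-coordinate is within $4(2/\sigma)^{j-1}$ of the pull-back of the zero graph along that word. There are $2^{j-1}$ words. ∎

For $R\ge1$, call a time $t$ *$R$-regular* for an orbit if, at times $t,\dots,t+R-1$, the orbit lies in the strips and its itinerary is a subword of $\alpha$.

**Proposition 6.2.** *Given $R$ and $\delta>0$, there are a map $F'$ arbitrarily $C^r$-close to $F_1$ and an arbitrarily large $n$ such that*
$$\int_{\mathbb T^2\times D}\frac1n\,\#\{0\le t<n:\ t\text{ is not $R$-regular for the $F'$-orbit of }z\}\,dz<\delta .$$

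*Proof.* All limits below are taken as $k_0\to\infty$.

**The kick.** The rectangle $Q'=A^{-2\ell}Q\subset N$ has sides $\lambda^{-3\ell}$ and $2$. Comparing $a$-coordinates shows that $A^iQ'\cap Q'=\emptyset$ for $1\le i\le2\ell$. Put
$$n=\lceil\lambda^{4\ell}\rceil,\qquad s=\lambda^{-5\ell}.$$

Choose a smooth $\chi_*:\mathbb T^2\to[0,1]$, supported in $Q'$ and equal to $1$ on a subset of relative area at least $1-4\vartheta$. Choose a smooth partition of unity $(\pi_i)$ of $\mathbb T^2$, with bounded multiplicity and with supports of diameter less than $s$. All these functions can be taken to have derivatives of order $j\le r$ bounded by $Cs^{-j}$.

Let $\zeta_i$ be independent uniform random variables in $[-1,1]$. Define $F_\zeta$ by adding
$$\lambda^{-6r\ell}\,\chi_*(\omega)\sum_i\zeta_i\pi_i(\omega)$$
to the $X$-component of $F_2$. This term has $C^r$ norm at most $C\lambda^{-r\ell}$. Hence $F_\zeta\to F_1$, uniformly in $\zeta$.

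Choose the initial point $z=(\omega,x,y)$ according to normalized Lebesgue measure, independently of $\zeta$. Call $t$ a *visit* if $A^t\omega\in Q'$. Call the visit *good* if $\chi_*(A^t\omega)=1$ and $A^{t+2\ell}\omega$ is good. Visits that are not good correspond to a subset of $Q'$ of relative area at most $6\vartheta$. A good visit *succeeds* if the fibre coordinate at time $t+\ell$ lies in $S\times B$.

**With probability tending to one, every good visit before time $n$ succeeds.** For $i\ne j$, the endomorphism $A^j-A^i$ preserves Lebesgue measure. So the points $A^t\omega$, $0\le t<n$, are pairwise at distance at least $s$, except with probability at most $Cn^2s^2\to0$.

Fix $z$ with this separation property, and fix a good visit $t<n$. Choose $i$ with $\pi_i(A^t\omega)\ge C^{-1}$, and condition on all the variables other than $\zeta_i$. By separation, the orbit up to time $t$ does not depend on $\zeta_i$. At time $t+1$, the $y$-coordinate is therefore fixed, while the $x$-coordinate is uniform on an interval of length at least $C^{-1}\lambda^{-6r\ell}$.

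The next $\ell-1$ steps are steps of $F_2$ over $N$. By Lemma 6.1, the visit fails with probability at most $C\lambda^{6r\ell}(4/\sigma)^\ell$. The sum over all good visits before time $n$ is at most
$$C\big(4\lambda^{6r+4}/\sigma\big)^\ell\to0 .$$

**Most times follow a good visit.** Put $T=\lceil\ell^2\lambda^{3\ell}\rceil$, so that $T=o(n)$. Call $t\in[T,n)$ *covered* if

* there is a visit in $[t-T,t]$;
* all visits in $[t-T,t]$ are good;
* there is no visit in $[t-2\ell,t+R]$.

The rectangle $A^{\lfloor3\ell/2\rfloor}Q'$ contains a disc of radius $C^{-1}\lambda^{-3\ell/2}$. By Lemma 5.1 and the invariance of Lebesgue measure, a given $t\in[T,n)$ fails to be covered with probability at most
$$Ce^{-\ell/C}+C\vartheta\ell^2+C(\ell+R)\lambda^{-3\ell}.$$
This tends to zero, since $\vartheta\ell^2=k_0^{14}e^{-k_0/6}$.

**Most covered times are regular.** Suppose that all good visits before time $n$ succeed. Let $t$ be covered, and let $t'$ be the last visit before $t$. From time $t'+1$ to time $t+R$, the orbit is an $F_2$-orbit. By Lemma 5.3, it runs through the cycles of the trap from time $t'+2\ell+1\le t$ on.

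Each half of a word $\beta_{n_k}$ is a subword of $\alpha$. So each cycle contains at most $2R+q$ covered times that are not $R$-regular. None of them is among the first $L_{k_0}/3$ times of the cycle. Hence their total number is at most $3(2R+q)n/L_{k_0}=o(n)$.

Altogether, the expected proportion of times $t<n$ that are not $R$-regular tends to zero. By Fubini's theorem, for large $k_0$ some value of $\zeta$ gives the required map $F'=F_\zeta$. ∎

**Proposition 6.3.** *There are maps $F^{(j)}\to F_1$ in $C^r$ and times $n_j\to\infty$ such that*
$$\int \mathsf d\big(e^{F^{(j)}}_{n_j}(z),\,\mu_\alpha^{F^{(j)}}\big)\,dz\to0 .$$

*Proof.* Apply Proposition 6.2 with $R=j$ and $\delta=2^{-j}$. For almost every $z$, the proportion of times before $n_j$ that are not $j$-regular for $F^{(j)}$ tends to zero, and the base orbit equidistributes.

Let $\mu$ be a limit point of $e_{n_j}^{F^{(j)}}(z)$ for such a $z$. It is $F_1$-invariant and projects to Lebesgue measure on $\mathbb T^2$. For each $R$, it gives full mass to the closed set of points for which time $0$ is $R$-regular under $F_1$. Indeed, the corresponding sets for $F^{(j)}$ eventually lie in any neighbourhood of that set.

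By invariance, $\mu$-almost every point has a full orbit whose itinerary is a shift of $\alpha$. So $\mu$ is carried by the finitely many disjoint graphs $H_{F_1}(\mathbb T^2\times\{\alpha'\})$, where $\alpha'$ runs over the orbit of $\alpha$. On their union, $F_1$ is conjugate to the product of $A$ and a cyclic permutation.

Since $\mu$ projects to Lebesgue measure, it is absolutely continuous with respect to $\mu_\alpha^{F_1}$. The latter is ergodic because $A$ is mixing. Thus $\mu=\mu_\alpha^{F_1}$. We conclude by dominated convergence and the continuity of $F\mapsto\mu^F_\alpha$. ∎

## 7. Proofs of the main results

*Proof of Theorem 2.1.* For periodic $\alpha\in\Sigma$ and $j\ge1$, let
$$\mathcal O_{\alpha,j}=\Big\{F\in\mathcal U_D:\ \int\mathsf d\big(e^F_n(z),\mu^F_\alpha\big)\,dz<2^{-j}\ \text{ for some }n\ge j\Big\}.$$
This set is open. Smooth maps are dense in $\mathcal U_D$, so Propositions 4.1 and 6.3 show that it is dense. Let $\mathcal R$ be the intersection of these countably many sets.

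Let $F\in\mathcal R$, and let $\nu$ be shift-invariant. Periodic measures are dense among the invariant measures of the full shift. So there are periodic sequences $\alpha^j$ with $\mu^F_{\alpha^j}\to\mu_\nu^F$. Let $n_j\ge j$ be given by $F\in\mathcal O_{\alpha^j,j}$. Then
$$\int\sum_j\mathsf d\big(e^F_{n_j}(z),\mu^F_{\alpha^j}\big)\,dz<\infty .$$
Hence $e^F_{n_j}(z)\to\mu^F_\nu$ for almost every $z$. ∎

*Proof of Corollary B.* Apply Theorem A to the two fixed points of the shift. Take a continuous function on the fibre that equals $x$ on $D$. Almost everywhere, its Birkhoff averages have lower limit less than $-0.4$ and upper limit greater than $0.4$. This proves the first assertion.

The times $n_j$ do not depend on the point. So dominated convergence gives
$$\frac1{n_j}\sum_{i<n_j}F^i_*\mathfrak m=\int e^F_{n_j}(z)\,d\mathfrak m(z)\to\mu_\nu^F$$
for every absolutely continuous probability $\mathfrak m$. Since $\nu$ is arbitrary, the second assertion follows.

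For the same reason, a set $\mathcal P$ as in the definition of $\mathcal E_F(\delta)$ must come within $\delta$ of every $\mu_\nu^F$. Let $p$ be prime. The shift has $P=(2^p-2)/p$ orbits of period $p$. Points on distinct orbits have itineraries that differ within $p$ steps. So the supports of the corresponding measures $\mu^F_\alpha$ are at mutual distance at least $C^{-1}\Lambda^{-p}$, where $\Lambda>1$ is a Lipschitz constant of $F$.

By the Gilbert–Varshamov bound, there are at least $e^{P/C}$ sets of $\lfloor P/2\rfloor$ such orbits, any two of which differ in at least $P/10$ elements. The uniform averages of the $\mu_\alpha^F$ over these sets are measures $\mu_\nu^F$ at mutual Wasserstein distance at least $C^{-1}\Lambda^{-p}$. Therefore
$$\mathcal E_F(\delta)\ge e^{P/C}\qquad\text{whenever }2\delta<C^{-1}\Lambda^{-p}.$$
By Bertrand's postulate we can choose such a prime $p$ comparable to $\log(1/\delta)$. This proves the third assertion. ∎
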